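\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\half}{\tfrac12}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Central $L$-values of modular forms with nebentypus]{On the non-vanishing of central $L$-values of modular forms with nebentypus}
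\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns the central $L$-values of newforms of fixed level and fixed non-trivial nebentypus. We prove that in each even weight the number of such newforms with vanishing central value is bounded by a constant depending only on the level. In particular the proportion of non-vanishing tends to one, and the same holds for twists of newforms on $\Gamma_0(N)$ by any fixed character of order greater than two. The proof applies the $p$-adic local Langlands correspondence at infinitely many primes, and concludes with a large sieve argument.
\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be a normalized newform of even weight $k\geq 2$ and nebentypus $\psi$, and normalize its $L$-function so that the centre is $s=\half$. If $\psi$ is trivial, the functional equation has a sign, and the sign $-1$ forces $L(\half,f)=0$. If $\psi$ is non-trivial, the functional equation relates $f$ to the different form $\bar f$ and forces nothing. One expects that in a natural family almost no central value vanishes unless it is forced to. The method of moments gives many non-zero values (see for instance \cite{Duk95}, \cite{IS00}, \cite{BF21}), but it stops well short of proportion one. For forms of level one and sign $+1$, it gives the proportion $\frac12$ on average over the weight in \cite{IS00} and $\frac15$ in each large weight in \cite{BF21}.

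Congruences modulo $2$ have recently given much more in level one. Jin \cite{Jin} proved that $L(\half,f)\neq0$ for every eigenform of level one and weight divisible by $4$. Xue \cite{Xue} proved that for a quadratic character of discriminant $D$, in the weights where the twisted sign is $+1$, at most $O(\sqrt{|D|k})$ twisted central values vanish. These results concern self-dual $L$-functions.

Here we treat the forms that are not self-dual, in arbitrary level. We know of no earlier result giving proportion one for a fixed non-trivial nebentypus as the weight grows. We obtain a bounded number of exceptions.

\begin{thm}\label{intro}
Let $\psi$ be a non-trivial even Dirichlet character modulo $N$. There is a constant $C(N)$ such that, for every even $k\geq2$, at most $C(N)$ newforms $f$ of weight $k$, level dividing $N$ and nebentypus $\psi$ satisfy $L(\half,f)=0$.
\end{thm}

The total number of these newforms grows linearly in $k$, so the proportion of vanishing is $O(1/k)$. The theorem covers the twists $f\otimes\chi$ of newforms with trivial character by a fixed $\chi$ with $\chi^2\neq1$. By a theorem of Kato it then controls Selmer groups over abelian fields (Corollary \ref{twists}). Exceptions do occur, for example among cubic twists of elliptic curves \cite{DFK04}. Our constant is not effective. We say nothing about odd weights, where the centre is not a critical point.

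The proof has three steps. First we fix a prime $p\equiv1\bmod 8N$. The newforms give points of a Noetherian ring acting on $p$-adically completed modular symbols, and we cut its spectrum into finitely many strata. On a stratum containing more than boundedly many forms in each weight, and for $k$ in a fixed class modulo $4$, the vanishing of the central value is a Zariski closed condition (Proposition \ref{closed}). With a theorem of Fu this gives a dichotomy: the central value vanishes either throughout the stratum or for boundedly many forms in each weight. The same strata work for all even quadratic twists that are unramified at $N$ and trivial at $p$.

The main difficulty is to exclude vanishing throughout a stratum, since the strata are not explicit. In the second step we vary the prime. A stratum for the prime $q$ contains twists by the Legendre symbol $\chi_q$ with the same density as untwisted forms. Hence, if Theorem \ref{intro} fails, it also fails after twisting by $\chi_q$, for \emph{every} prime $q\equiv1\bmod 8N$ (Proposition \ref{transfer}). Returning to a fixed $p$, we find one stratum on which $L(\half,f\otimes\chi_q)$ vanishes for a set of primes $q$ of positive upper density. In the third step we show analytically that a positive proportion of the forms cannot have so many vanishing twists in common (Proposition \ref{analytic}).

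Several ingredients go back to earlier work. The use of the modular symbol $\{0,\infty\}$ as a functional on completed cohomology is due to Emerton \cite{Eme05}, and Colmez and Wang \cite{CW} relate it to Kato's Euler system. Counting forms of growing weight by means of Iwasawa modules is the method of Marshall \cite{Mar12} and Fu \cite{Fu24}. The splitting of a two-dimensional space into two signed lines in Proposition \ref{closed} is an automorphic counterpart of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}. The idea that these lines vary in families and detect the central local condition is theirs, although we prove what we need directly.

\section{Background}
\subsection{The $p$-adic local Langlands correspondence}
Let $p\geq5$ and let $E/\Q_p$ be a finite extension with ring of integers $\cO$. Put $G=\mathrm{PGL}_2(\Q_p)$ and $K=\mathrm{PGL}_2(\Z_p)$, and write
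$$\alpha=\mat p001,\qquad \beta=\mat{1+p}001,\qquad w=\mat0{-1}10,\qquad u(x)=\mat1x01 .$$
Let $T_0\cong\Z_p^\times$ be the diagonal subgroup of $K$ and $\mu\subset T_0$ its torsion subgroup.

Let $\cC$ be the abelian category of Pontryagin duals of admissible smooth representations of $G$ on torsion $\cO$-modules. Its objects $Q$ are finitely generated over $\cO[[K]]$. The spaces $Q[1/p]$ are the duals of the admissible unitary Banach representations of $G$. An object of $\cC$ meets only finitely many blocks. We fix a finite set of blocks, enlarge $E$ so that their irreducible objects are absolutely irreducible, and let $Z$ be the product of their centres.

\begin{thm}[Pa\v sk\=unas]\label{blocks}
Let $Q\in\cC$ lie in the chosen blocks.
\begin{enumerate}
\item The ring $Z$ is a finite product of complete Noetherian local $\cO$-algebras with finite residue fields. It acts continuously on $Q$, and $\mathrm{End}_\cC(Q)$ is a finite $Z$-module.
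\item If the Jacobson radical of $Z$ kills $Q$, then $Q$ has finite length.
\item Let $E'/E$ be finite. Let $\Pi$ be an absolutely irreducible admissible unitary $E'$-Banach representation in these blocks, whose image under Colmez's functor is two-dimensional and absolutely irreducible. Then $Z$ acts on $\Pi$ by a character. Any admissible unitary $E'$-Banach representation in these blocks on which $Z$ acts by this character is a finite direct sum of copies of $\Pi$.
\end{enumerate}
\end{thm}
See \cite[Theorems 1.5, 1.10, 1.11]{Pas13} and \cite{PT21}. The dual of a block is the category of compact modules over a ring that is finite over its Noetherian centre, and objects of $\cC$ give finitely generated modules. This yields (1), (2) and the finite length in (3). The category of finite length Banach representations supported at the point in (3) is anti-equivalent to that of finite length modules over the completion of $Z\otimes_\cO E'$ at that point, which gives the semisimplicity.

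For even $k\geq2$ let $V_k$ be the space of polynomials in $z$ of degree at most $k-2$, with the action of $G$ given by
$$(g^{-1}P)(z)=\det(g)^{1-k/2}(cz+d)^{k-2}P\Big(\frac{az+b}{cz+d}\Big),\qquad g=\mat abcd .$$
The polynomial $P_0=z^{k/2-1}$ is fixed by the diagonal torus, and
$$wP_0=\varepsilon_kP_0,\qquad \varepsilon_k=(-1)^{k/2-1}.$$
Let $\mathbf T$ be the adjacency operator of the tree $G/K$, acting on $C_c(G/K)\otimes V_k$.

\begin{thm}[Berger--Breuil \cite{BB10}, Pa\v sk\=unas \cite{Pas09}]\label{BB}
Let $a_p\in E'$ have positive valuation, with $p^{1-k/2}a_p\neq\pm(p+1)$. The universal unitary completion $\Pi(k,a_p)$ of
$$(C_c(G/K)\otimes V_k)/(\mathbf T-p^{1-k/2}a_p)$$
is admissible and absolutely irreducible. It corresponds to a twist of the absolutely irreducible crystalline representation $V_{k,a_p}$.
\end{thm}

For a representation $L$ of $G_{\Q_p}$, let $D(L)$ be its $(\varphi,\Gamma)$-module. Let $\Psi$ be the usual left inverse of $\varphi$, and $D^\sharp(L)\subset D(L)$ Colmez's compact submodule, on which $\Psi$ is surjective.

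\begin{thm}[Berger \cite{Ber10}, Berger--Breuil \cite{BB10}, Colmez \cite{Col10b}]\label{borel}
The dual of a supersingular mod $p$ representation of $G$ is isomorphic to $\varprojlim_\Psi D^\sharp(L)$ for a two-dimensional mod $p$ representation $L$. The dual of $\Pi(k,a_p)$ is isomorphic to $(\varprojlim_\Psi D^\sharp(L))[1/p]$ for a lattice $L$ in a twist of $V_{k,a_p}$. Up to inversion, $\alpha$ acts as $\Psi$ and $T_0$ acts through the cyclotomic Galois group.
\end{thm}
Different normalizations twist the action of the torus by a character, which we have absorbed into $L$.

\subsection{Completed modular symbols}\label{symbols}
Fix $N$ and $\psi$ as in Theorem \ref{intro}, a prime $p\equiv1\bmod 8N$, and an isomorphism $\mathbb C\cong\bar\Q_p$. Assume that $E$ contains the values of $\psi$. Let $\Gamma$ be the group of $\gamma=\mat abcd\in\mathrm{GL}_2(\Z[1/p])$ with $\det\gamma>0$ and $c\equiv0\bmod N$, and put $\psi(\gamma)=\psi(d)$. Let $\Delta$ be the group of degree zero divisors on $\mathbb P^1(\Q)$, and write $\{r,s\}=(s)-(r)$.

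Let $H$ be the space of additive maps $\Phi:\Delta\to C(G,E)$ such that
$$\Phi(\gamma D)(\gamma g)=\psi(\gamma)\Phi(D)(g)\qquad(\gamma\in\Gamma),$$
with $G$ acting by right translation. We have $G=\Gamma K$, and the elements of $\Gamma$ with image in $K$ form $p^\Z\Gamma_0(N)$. Since $\Delta$ is finitely generated over $\Z[\Gamma_0(N)]$, restriction to $K$ identifies $H$ with a closed $K$-stable subspace of some $C(K,E)^n$. Thus $H$ is an admissible unitary Banach representation, whose unit ball $H^0$ consists of the $\cO$-valued $\Phi$. Put
$$M=\Hom_\cO(H^0,\cO)\in\cC,$$
and take for the chosen blocks those meeting $M$. For primes $\ell\nmid Np$ the Hecke operators
$$(T_\ell\Phi)(D)(g)=\sum_\gamma\psi(\gamma_{11})\Phi(\gamma D)(\gamma g),\qquad \gamma=\mat\ell001,\ \mat1j0\ell\quad(0\leq j<\ell),$$
commute with $G$ and with each other. Let $A\subset\mathrm{End}_\cC(M)$ be the $Z$-algebra they generate. It is commutative, and Noetherian by Theorem \ref{blocks}(1).

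Let $\cF_k$ be the set of newforms of weight $k$, level dividing $N$ and nebentypus $\psi$. A map $\phi\in\Hom_K(V_k,H)$ is the same thing as the classical modular symbol $(D,P)\mapsto\phi(P)(D)(1)$. By the Eichler--Shimura isomorphism (see \cite{AS86}),
\begin{equation}\label{ES}
\Hom_K(V_k,H)\otimes_E\bar\Q_p=\mathrm{Eis}_k\oplus\bigoplus_{f\in\cF_k}H_f .
\end{equation}
Here $\dim\mathrm{Eis}_k$ is bounded. The space $H_f$ is spanned by the symbols $\int_Df(dz)P(z)\,dz$ of the oldforms of $f$ and by their conjugates under $\mat{-1}001$, so $2\leq\dim H_f\leq2N$. The summands are separated by the $T_\ell$, and so they are stable under $A$.

Let $\cF_k^\circ\subset\cF_k$ consist of the forms for which $a_p(f)$ has positive valuation. By Hida \cite{Hid86}, $|\cF_k\setminus\cF_k^\circ|$ is bounded independently of $k$.

For $\phi\in H_f$ and $g\in G$ put $\phi_g(P)=g\,\phi(g^{-1}P)$. This depends only on $gK$ and satisfies $h\phi_g(P)=\phi_{hg}(hP)$, so it defines a $G$-map from $C_c(G/K)\otimes V_k$ to $H\otimes\bar\Q_p$. The neighbours of $K$ in the tree are the $\gamma^{-1}K$ with $\gamma=\mat p001,\mat1j0p$, and these $\gamma$ lie in $\Gamma$. It follows that $\mathbf T$ acts on this map by $p^{1-k/2}a_p(f)$.

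For $f\in\cF_k^\circ$, Theorem \ref{BB} applies because of Deligne's bound. So each $\phi\in H_f$ extends to a $G$-map
$$\Pi_f:=\Pi(k,a_p(f))\longrightarrow H\otimes E'$$
for a large enough $E'$. By Theorem \ref{blocks}(3), $A$ acts on the images of all these maps by a single character $x_f$. The same theorem and \eqref{ES} show that the full eigenspace is
\begin{equation}\label{eigen}
(H\otimes E')[x_f]\cong\Pi_f\otimes H_f .
\end{equation}

Let $\xi$ be the character of $\Q_p^\times$ that is trivial on $p$ and equals the Legendre symbol on $\Z_p^\times$. Then $\xi\circ\det$ is a character of $G$ trivial on $\Gamma$. Multiplication by it is an automorphism $\iota$ of $H$ with
$$g\iota=\xi(\det g)\,\iota g,\qquad T_\ell\,\iota=\xi(\ell)\,\iota T_\ell .$$
For $f\in\cF_k^\circ$ and $\phi\in H_f$ non-zero, $\iota\phi(\Pi_f)$ is a copy of $\Pi_f\otimes\xi\circ\det$. Hence $A$ acts on these spaces by a second character $x_f'$. We view $x_f$ and $x'_f$ also as points of $\mathrm{Spec}\,A[1/p]$.

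\subsection{The periods}
Let $\eta$ be an even primitive character with $\eta^2=1$, of conductor $m$ prime to $N$. We allow $\eta=1$. Put
$$\mathrm{Per}_\eta(\phi)=\sum_{j\bmod m}\eta(j)\,\phi\big(u(j/m)P_0\big)(\{j/m,\infty\})(1).$$
On the symbol of a cusp form $F$ this is $\sum_j\eta(j)\int_0^{i\infty}F(z+j/m)z^{k/2-1}dz$, and conjugation by $\mat{-1}001$ does not change it. For $F(z)=f(dz)$ it is a non-zero multiple of $L(\half,f\otimes\eta)$. Therefore
\begin{equation}\label{period}
L(\half,f\otimes\eta)=0\iff\mathrm{Per}_\eta\text{ vanishes on }H_f .
\end{equation}
We call $\eta$ \emph{split} if moreover $\eta(p)=1$. For split $\eta$ define $\delta_\eta\in M$ by
$$\delta_\eta(\Phi)=\sum_{j\bmod m}\eta(j)\,\Phi(\{j/m,\infty\})(u(j/m)).$$
The quantity $\Phi(\{x,\infty\})(u(x))$ depends only on $x\in\Q/\Z[1/p]$, and replacing $\Phi$ by $\alpha\Phi$ replaces $x$ by $x/p$. Hence $\alpha\delta_\eta=\delta_\eta$.

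We say that a $T_0$-fixed vector $v$ has \emph{sign} $\varepsilon$ if $w\alpha^nv=\varepsilon v$ for some $n\in\Z$.

\begin{lemma}\label{vectors}
Let $f\in\cF_k$ and $\phi\in H_f$.
\begin{enumerate}
\item The vector $\phi(P_0)$ is fixed by $T_0$ and has sign $\varepsilon_k$. For split $\eta$ we have $\delta_\eta(\phi(P_0))=\mathrm{Per}_\eta(\phi)$.
\item The vector $v'_\phi=\iota\sum_{j=1}^{p-1}\xi(j)\,\phi_{u(j/p)}(P_0)$ is fixed by $T_0$ and has sign $\varepsilon_k$. We have $\delta_1(v'_\phi)=\mathrm{Per}_{\chi_p}(\phi)$, where $\chi_p$ is the Legendre symbol.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $T_0$, $w$ and $u(j/m)$ lie in $K$.

In (2), the element $\mat t001\in T_0$ sends $u(j/p)K$ to $u(tj/p)K$. It therefore multiplies the sum by $\xi(t)$ and fixes $v'_\phi$. If $jj'\equiv-1\bmod p$, then
$$w\alpha^2u(j/p)=p\cdot u(j'/p)\begin{pmatrix}-j'&-(1+jj')/p\\p&j\end{pmatrix},$$
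and the last matrix is in $\mathrm{SL}_2(\Z)$. As $\xi(-1)=1$, we get $w\alpha^2v'_\phi=\varepsilon_kv'_\phi$. Finally $u(j/p)\in\Gamma$, so
$$\phi_{u(j/p)}(P_0)(\{0,\infty\})(1)=\phi\big(u(-j/p)P_0\big)(\{-j/p,\infty\})(1).$$
Summing against $\xi(j)$ gives the last assertion.
\end{proof}

No $f\in\cF_k$ is self-dual. Otherwise we would have $f\otimes\psi^{-1}=f$, so $f$ would be induced from the quadratic field of $\psi$. This field is real, which is impossible in weight $k\geq2$. So the following special case of \cite[Theorem A]{FH95} is available.

\begin{thm}[Friedberg--Hoffstein]\label{FH}
For each $f\in\cF_k$ there is a split $\eta$ with $L(\half,f\otimes\eta)\neq0$.
\end{thm}

\subsection{Theorem of Fu and a counting lemma}
Let $K_1$ be the kernel of $K\to\mathrm{PGL}_2(\mathbb F_p)$. It is isomorphic to the first congruence subgroup of $\mathrm{SL}_2(\Z_p)$.

\begin{thm}[Fu, {\cite[Theorem 1.4]{Fu24}}]\label{Fu}
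Let $Q$ be a finitely generated $\cO[[K_1]]$-module. For $i\geq1$, the dimension of $H_i(K_1,Q\otimes_\cO V_k)$ is bounded independently of $k$.
\end{thm}

\begin{lemma}\label{count}
Let $U\subset\mathrm{Spec}\,A$ be locally closed. There is a number $r(U)\geq0$ in $[K:K_1]^{-1}\Z$ such that, for even $k$,
$$\sum_{f\in\cF_k^\circ,\ x_f\in U}\dim H_f=r(U)k+O_U(1),\qquad
\sum_{f\in\cF_k^\circ,\ x'_f\in U}\dim H_f=r(U)k+O_U(1).$$
\end{lemma}
\begin{proof}
By subtraction we may assume $U=V(\fa)$ for an ideal $\fa$. Put $Q=M/\fa M$, and let $\tau$ be $1$ for the first sum and $\xi\circ\det$ for the second. By \eqref{ES} and its image under $\iota$, the sum differs by $O(1)$ from
$$\dim\Hom_K(V_k\otimes\tau,H[\fa])=\dim H_0(K,Q\otimes V_k\otimes\tau).$$
The higher homology groups of $K$ are quotients of those of $K_1$. So by Theorem \ref{Fu} we may replace this dimension by the Euler characteristic.

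The group $K$ has no element of order $p$, so $\cO[[K]]$ has finite global dimension (see \cite{AB06}). It is thus enough to compute $\dim(P\otimes V_k\otimes\tau)_K$ for a finitely generated projective module $P$. Let $\bar P$ be the reduction of $P_{K_1}$, which is a projective module for $K/K_1$. In terms of Brauer characters, the dimension is
$$\frac1{[K:K_1]}\sum_{g\in K/K_1\ p\text{-regular}}\chi_{\bar P}(g)\,\chi_{\bar V_k}(g)\,\tau(g).$$
For $g\neq1$ we have $\chi_{\bar V_k}(g)=\sum_{|j|<k/2}\zeta^j$ for a root of unity $\zeta\neq1$, and this is bounded. The term $g=1$ is $(k-1)\dim\bar P/[K:K_1]$, which does not depend on $\tau$.
\end{proof}

\subsection{Notations and Conventions}
\begin{enumerate}
\item The level $N$ and the character $\psi\neq1$ are fixed, and implied constants may depend on them. Weights are even. We write $\cF=\bigcup_k\cF_k$.
\item A subset of $\cF$ is \emph{thin} if its intersections with the $\cF_k$ have bounded size.
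\item For a prime $q\equiv1\bmod 8N$ we put $\chi_q=(\frac\cdot q)$. It is even, and $\chi_q(\ell)=1$ for all primes $\ell\mid N$.
\item We put $\lambda_f(n)=a_n(f)n^{-(k-1)/2}$. A sum $\sum'$ runs over positive integers prime to $N$.
\item We fix a completely multiplicative function $\theta$ on the positive integers prime to $N$ with $\theta^2=\psi$, and write $\lambda_f(n)=\theta(n)e_f(n)$. Then $e_f$ is real and multiplicative, $e_f(\ell)\in[-2,2]$, and $e_f(\ell^j)=U_j(e_f(\ell))$, where $\sum_jU_j(x)t^j=(1-xt+t^2)^{-1}$.
\end{enumerate}

\section{Some Mean Value Estimates}
For $f\in\cF_k$ put $\omega_f=\Gamma(k-1)(4\pi)^{1-k}\sum_F|a_1(F)|^2$, where $F$ runs over an orthonormal basis of the span of the forms $f(dz)$ in $S_k(N,\psi)$. For a function $\Xi$ on $\cF$ and large $R$, let $\EE_R[\Xi]$ be the average of $\sum_{f\in\cF_k}\omega_f\Xi(f)$ over the even $k\in(R,2R]$.

We use two standard facts. The Petersson formula \cite[Chapter 14]{IK04}, with the bound $|J_{k-1}(x)|\leq(x/2)^{k-1}/(k-1)!$, gives
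\begin{equation}\label{orth}
\EE_R[e_f(m)e_f(n)]=\mathbf 1_{m=n}+O(2^{-R})
\end{equation}
for $m,n\leq R^{1/2}$ prime to $N$. The spectral large sieve (\cite[Theorem 2]{DI82}, and \cite[Proposition 4.7]{Dra17} with nebentypus) gives, for any $c_n\in\mathbb C$,
\begin{equation}\label{sieve}
\EE_R\Big[\Big|\sideset{}{'}\sum_{Y<n\leq2Y}c_ne_f(n)\Big|^2\Big]\ll\Big(1+\frac{Y^{11/10}}{R^2}\Big)\sum_n|c_n|^2 .
\end{equation}

\begin{lemma}\label{natural}
For any $\cS\subset\cF$, the number of $f\in\cS$ of weight in $(R,2R]$ is $O\big(R^2\,\EE_R[\mathbf 1_\cS]^{1/2}\big)$.
\end{lemma}
\begin{proof}
Let $D_f(s)=\sum'e_f(n^2)n^{-s}$. This is $L(s,\mathrm{Ad}f)/\zeta(2s)$ with the Euler factors at $N$ removed. The Rankin--Selberg formula for the Petersson norm of $f$ gives $k\,\omega_fD_f(1)\gg1$. By Cauchy--Schwarz it suffices to prove $\EE_R[D_f(1)^2]\ll1$.

The function $D_f$ is holomorphic for $\mathrm{Re}\,s>\half$ by \cite{GJ78}, and the convexity bound gives $D_f(s)\ll R^{1/3}|s|$ on $\mathrm{Re}\,s=\frac34$. Shifting a contour to this line, we obtain
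$$D_f(1)=\sideset{}{'}\sum_{n\leq R^{3/2}}\frac{e_f(n^2)}n\exp(-n/R^{4/3})+O(1).$$
The terms with $n\leq R^{1/4}$ have mean square $O(1)$ by \eqref{orth}. The others form $O(\log R)$ blocks $Y<n^2\leq2Y$ with $R^{1/2}\leq Y\leq R^3$. By \eqref{sieve}, each block has mean square $\ll(1+Y^{11/10}R^{-2})Y^{-1/2}\ll R^{-1/5}$.
\end{proof}

In the next two lemmas $\kappa>0$ is fixed and $X$ is large. We let $\cP$ be a set of $J\geq\kappa\,\pi(X)$ primes $q\equiv1\bmod 8N$ in $(\sqrt X,X]$, and put
\begin{equation}\label{defB}
b(n)=\frac1J\sum_{q\in\cP}\chi_q(n),\qquad B(f)=\sideset{}{'}\sum_{n\leq X^3}\frac{\theta(n)b(n)e_f(n)}{\sqrt n}.
\end{equation}

\begin{lemma}\label{characters}
\begin{enumerate}
\item The sum of $b(s)^2$ over the squarefree $s\leq(\log X)^{20}$ is at most $2/\kappa$.
\item For $n_0\geq1$ we have $\sum_{n_0<n\leq X^3}b(n)^2/n\ll_\kappa n_0^{-1/2}+(\log X)^{-4/5}$.
\end{enumerate}
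\end{lemma}
\begin{proof}
Let $\Sigma$ be the sum in (1). Cauchy--Schwarz and the Siegel--Walfisz theorem give
$$\Sigma^2=\Big(\frac1J\sum_{q\in\cP}\sum_sb(s)\chi_q(s)\Big)^2\leq\frac1J\sum_{\substack{2<q\leq X\\ q\text{ prime}}}\Big(\sum_sb(s)\Big(\frac sq\Big)\Big)^2\leq\frac{2\pi(X)}J\,\Sigma .$$
This proves (1). For (2) we separate two ranges.

\textbf{Case (i)} $n\leq(\log X)^{20}$.
Write $n=st^2$ with $s$ squarefree, so that $b(n)=b(s)$. For each $s$, the sum of $1/(st^2)$ over $st^2>n_0$ is $O(n_0^{-1/2})$. Now apply (1).

\textbf{Case (ii)} $(\log X)^{20}<n\leq X^3$.
Expand $b(n)^{10}=J^{-10}\sum_lc(l)(\frac nl)$, where $l\leq X^{10}$ is odd and $\sum_lc(l)^2\leq10!\,J^{10}$. Let $Y\leq2X^3$. There are $O(Y\log Y)$ pairs $n,n'\leq Y$ with $nn'$ a square. For the other pairs, the sum of $(\frac{nn'}l)$ over odd $l\leq X^{10}$ is $O(Y^2)$ by periodicity. Cauchy--Schwarz in $l$ gives
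$$\sum_{n\leq Y}b(n)^{10}\ll J^{-5}\big(X^{10}Y\log Y+Y^4\big)^{1/2}\ll(\log X)^6Y^{1/2}.$$
By H\"older's inequality, $Y^{-1}\sum_{n\leq Y}b(n)^2\ll(\log X)^{6/5}Y^{-1/10}$. Summing over dyadic $Y\geq(\log X)^{20}$ gives $O((\log X)^{-4/5})$.
\end{proof}

\begin{lemma}\label{phase}
There are complex numbers $u_f$ of modulus one, depending only on $f$, with the following property. Let $\cS\subset\cF$ be such that $L(\half,f\otimes\chi_q)=0$ for all $f\in\cS$ and $q\in\cP$. Then, with $R=X^{100}$,
$$\EE_R\big[\mathbf 1_\cS\cdot(\mathrm{Re}\,u_fB(f))^2\big]\ll_\kappa X^{-1/2}.$$
\end{lemma}
\begin{proof}
Let $N_f$ and $W_f$ be the level and root number of $f$. Since $q\equiv1\bmod 8N$, the form $f\otimes\chi_q$ has level $N_fq^2$, root number $W_f$, and the same Euler factors as $f$ at the primes dividing $N$ (see \cite[Chapter 14]{IK04}). Let $E_f(s)$ be the product of these factors at $\half+s$. It is holomorphic, and bounded above and below, on $\mathrm{Re}\,s\geq-\frac14$. Put
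$$\rho_f(s)=E_f(s)\Big(\frac{\sqrt{N_f}}{2\pi}\Big)^s\frac{\Gamma(k/2+s)}{\Gamma(k/2)}e^{s^2},\qquad \Upsilon_f(y)=\frac1{2\pi i}\int_{(2)}\rho_f(s)y^{-s}\frac{ds}s .$$
The approximate functional equation \cite[Theorem 5.3]{IK04} reads
$$L(\half,f\otimes\chi_q)=S_q(f)+W_f\overline{S_q(f)},\qquad S_q(f)=\sideset{}{'}\sum_n\frac{\lambda_f(n)\chi_q(n)}{\sqrt n}\Upsilon_f(n/q).$$
Let $S(f)$ be the average of $S_q(f)$ over $\cP$. Then $\mathrm{Re}(W_f^{-1/2}S(f))=0$ for $f\in\cS$. We take $u_f=W_f^{-1/2}E_f(0)/|E_f(0)|$. It remains to show that $S(f)-E_f(0)B(f)$ has mean square $O(X^{-1/2})$.

For $\sigma\geq-\frac14$ in a bounded range we have $\rho_f(\sigma+it)\ll R^\sigma e^{-t^2}$. Hence
$$\Upsilon_f(y)=E_f(0)+O\big((y/R)^{1/4}\big),\qquad \Upsilon_f(y)\ll(R/y)^{10}.$$
By Deligne's bound, the terms of $S(f)$ with $n\leq X^3$ give $E_f(0)B(f)+O(1/X)$, and those with $n>R^{3/2}$ give $O(1/X)$.

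For the remaining terms, move the contour to $\mathrm{Re}\,s=1/\log R$. Their sum is
$$\frac1{2\pi i}\int\rho_f(s)\sideset{}{'}\sum_{X^3<n\leq R^{3/2}}\frac{\lambda_f(n)b_s(n)}{n^{1/2+s}}\,\frac{ds}s,\qquad b_s(n)=\frac1J\sum_{q\in\cP}\chi_q(n)q^s .$$
For $q\neq q'$ the character $\chi_q\chi_{q'}$ is non-principal of modulus at most $X^2$. So for $Y\geq X^3$,
$$\sum_{Y<n\leq2Y}\frac{|b_s(n)|^2}n\ll\frac1J+\frac{X^2}Y\ll\frac{\log X}X .$$
Apply \eqref{sieve} to each of the $O(\log R)$ dyadic blocks, and Minkowski's inequality to the sum of the blocks and to the integral. The mean square is $O((\log X)^5/X)$.
\end{proof}

Let $\Omega=\prod_{\ell\nmid N}[-2,2]$, with coordinates $x_\ell$ and the product of the Sato--Tate measures. The functions $e(n)=\prod_{\ell^j\|n}U_j(x_\ell)$ are orthonormal in $L^2(\Omega)$.

\begin{lemma}\label{model}
Let $\ell_0\nmid N$ be a prime with $\psi(\ell_0)\neq1$. Let $c^+$ and $c^-$ be real sequences such that $\sum'c^\pm(n)^2/n<\infty$ and
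$$c^\pm(1)=1,\qquad c^\pm(nt^2)=c^\pm(n),\qquad c^\pm(\ell_0n)=\pm c^\pm(n).$$
Put $\mathbf B^\pm=\sum'\theta(n)c^\pm(n)e(n)/\sqrt n\in L^2(\Omega)$. Then $\mathrm{Im}(\mathbf B^+\overline{\mathbf B^-})\neq0$ almost surely.
\end{lemma}
\begin{proof}
Let $\mathbf B$ be either of the two series, let $\ell\nmid N$, and put $z=\theta(\ell)/\sqrt\ell$. Since $c^\pm(n\ell^2)=c^\pm(n)$, we have
$$\mathbf B=\mathbf B_0\sum_{j\text{ even}}U_j(x_\ell)z^j+\mathbf B_1\sum_{j\text{ odd}}U_j(x_\ell)z^j,$$
where $\mathbf B_0$ and $\mathbf B_1$ do not involve $x_\ell$. When the other coordinates are fixed, this is a rational function of $x_\ell$, so it vanishes identically or at finitely many points. Up to a null set, the event $\mathbf B=0$ therefore does not depend on $x_\ell$. This holds for each $\ell$, so the event has probability $0$ or $1$ by Kolmogorov's law. As $\int\mathbf B=1$, the probability is $0$.

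Now take $\ell=\ell_0$ and $x=x_{\ell_0}$. Then $\mathbf B^\pm=\mathbf B_0^\pm/(1\mp xz+z^2)$, and so almost surely
$$\frac{\mathbf B^+}{\mathbf B^-}=\frac{\mathbf B^+_0}{\mathbf B^-_0}\cdot\frac{\zeta+x}{\zeta-x},\qquad\zeta=z+z^{-1}.$$
The number $\zeta$ is not real, because $|z|\neq1$ and $\theta(\ell_0)\neq\pm1$. As $x$ runs over $\mathbb R$, the right side thus moves injectively along a circle of finite radius. It is real for at most two values of $x$.
\end{proof}

\section{Towards elimination of vanishing strata}
In this section $p\equiv1\bmod 8N$ is fixed, and we use the notation of \S\ref{symbols}. For an $\cO[G]$-module $Q$, let $h_2(Q)$, $h_1(Q)$, $h_0(Q)$ be the homology groups of the complex
$$Q^\mu\xrightarrow{\ m\mapsto((\beta-1)m,\,(\alpha-1)m)\ }Q^\mu\oplus Q^\mu\xrightarrow{\ (m_1,m_2)\mapsto(\alpha-1)m_1-(\beta-1)m_2\ }Q^\mu .$$
The order of $\mu$ is prime to $p$, so short exact sequences of modules give long exact sequences.

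Since $w$ inverts the torus, the rule $(m_1,m_2)\mapsto(\alpha^{-1}wm_1,\beta^{-1}wm_2)$ defines a functorial involution of $h_1(Q)$. We denote its eigenspaces by $h_1^\pm(Q)$ and the components of a class $m$ by $m^\pm$.

Suppose that $Q$ is paired equivariantly with a representation, and that $v$ is a $T_0$-fixed vector of the latter. Then $\langle(m_1,m_2),v\rangle=m_1(v)$ is well defined on $h_1(Q)$. The cycle condition shows that it is unchanged when $v$ is replaced by $\alpha v$. Consequently
\begin{equation}\label{sign}
\langle m,v\rangle=\langle m^\varepsilon,v\rangle\quad\text{if $v$ has sign $\varepsilon$.}
\end{equation}
For split $\eta$, let $[\eta]\in h_1(M)$ be the class of $(m_1,0)$, where $m_1$ is the average of $\delta_\eta$ over $\mu$. Then $\langle[\eta],v\rangle=\delta_\eta(v)$.

\begin{lemma}\label{local}
\begin{enumerate}
\item For $f\in\cF_k^\circ$ we have $h_0(\Pi_f^*)=0$ and $\dim h_1(\Pi_f^*)=2$.
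\item If $Q\in\cC$ lies in the chosen blocks and has finite length, then the groups $h_i(Q)$ are finite.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q=\varprojlim_\Psi D^\sharp(L)$. The projection $Q\to D^\sharp(L)$ is onto. On its kernel $\Psi$ is topologically nilpotent, so $\Psi-1$ is bijective there. The operator $\Psi-1$ is also bijective on $D(L)/D^\sharp(L)$, by \cite[\S II.5]{Col10a}. Our complex is thus quasi-isomorphic to the $\Psi$-version of Herr's complex, and
$$h_i(Q)\cong H^{2-i}(G_{\Q_p},L)$$
by \cite{CC99}. Now Theorem \ref{borel}, Tate duality and the Euler characteristic formula give (1). They also give (2) for duals of supersingular representations.

The other irreducible representations are characters, principal series and twists of the Steinberg representation \cite{BL94}. As representations of the torus, the last two agree with the regular representation $C_c^\infty(\Q_p^\times)$ up to finite-dimensional pieces. On the $\mu$-invariants of this space, $\beta-1$ is onto with kernel $C_c(\Z)$. On $C_c(\Z)$ the operator $\alpha-1$ is injective with one-dimensional cokernel. Part (2) follows by duality and d\'evissage.
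\end{proof}

\begin{prop}\label{finite}
If $Q\in\cC$ lies in the chosen blocks, then each $h_i(Q)$ is a finitely generated $Z$-module.
\end{prop}
\begin{proof}
Suppose not, and choose a counterexample $Q$ whose annihilator in $Z$ is maximal. By Theorem \ref{blocks}(2) and Lemma \ref{local}(2), some $y$ in the Jacobson radical of $Z$ does not kill $Q$. The kernel $Q[y]$ and the quotient $Q/yQ$ have larger annihilators, so the proposition holds for them.

Multiplication by $y$ factors as $h_i(Q)\to h_i(yQ)\to h_i(Q)$. The cokernels of these two maps embed in $h_{i-1}(Q[y])$ and $h_i(Q/yQ)$. Hence $h_i(Q)/yh_i(Q)$ is finitely generated. Since $h_i(Q)$ is a compact $Z$-module, it is finitely generated by Nakayama's lemma, a contradiction.
\end{proof}

\begin{prop}\label{strata}
The space $\mathrm{Spec}\,A[1/p]$ is a finite disjoint union of sets $U=V(\fp)\setminus V(t)$, with $\fp\subset A$ prime and $t\in pA\setminus\fp$, such that:
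\begin{enumerate}
\item the modules $h_i(M/\fp M)[1/t]$ and $h_1^\pm(M/\fp M)[1/t]$ are free of finite rank over $(A/\fp)[1/t]$;
\item for every proper closed subset $Y\subset U$, the set of $f$ with $x_f\in Y$ is thin.
\end{enumerate}
\end{prop}
\begin{proof}
By Noetherian induction it suffices to find such a $U$ that is open in a given non-empty closed set. Let $\fp$ be the generic point of one of its irreducible components. The numbers of Lemma \ref{count} lie in a discrete set, so we may choose $t\notin\fp$ with $r(V(\fp)\setminus V(t))$ minimal. This number does not change when $t$ is replaced by a multiple outside $\fp$.

We may therefore assume that $t\in pA$ and that $t$ vanishes on the other components. By Proposition \ref{finite} and generic freeness, we may also assume (1). If $Y$ is as in (2), then $Y\subset V(t')$ for some $t'\notin\fp$. Minimality gives $r(U\setminus V(t'))=r(U)$, and so $r(U\cap V(t'))=0$. Now (2) follows from Lemma \ref{count}.
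\end{proof}

We fix such a partition and call its members \emph{strata}. A stratum $U$ is \emph{thick} if $r(U)>0$. For split $\eta$ and a sign $\varepsilon$, let $[\eta]^\varepsilon_U$ be the image of $[\eta]^\varepsilon$ in the free module $h_1^\varepsilon(M/\fp M)[1/t]$.

\begin{prop}\label{closed}
Let $U$ be a thick stratum, let $\eta$ be split, and let $f\in\cF_k^\circ$ with $x_f\in U$. Then $L(\half,f\otimes\eta)=0$ if and only if $[\eta]^{\varepsilon_k}_U$ vanishes at $x_f$.
\end{prop}
\begin{proof}
Put $A'=A/\fp$ and $M'=M/\fp M$, and view a large enough $E'$ as an $A'$-algebra through $x_f$. By \eqref{eigen} we have $M'\otimes_{A'}E'\cong\Pi_f^*\otimes H_f^*$.

\textbf{Claim 1.} The natural map
\begin{equation}\label{fibre}
h_1(M')\otimes_{A'}E'\longrightarrow h_1(M'\otimes_{A'}E')=h_1(\Pi_f^*)\otimes H_f^*
\end{equation}
is an isomorphism.

Tensor the complex defining the $h_i(M')$ with a free resolution of the $A'$-module $E'$. By Proposition \ref{strata}(1), $\Tor^{A'}_j(h_i(M'),E')=0$ for $j>0$. So the total complex has first homology $h_1(M')\otimes E'$, and the other spectral sequence gives an exact sequence
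$$h_0\big(\Tor_1^{A'}(M',E')\big)\longrightarrow h_1(M')\otimes E'\longrightarrow h_1(M'\otimes E')\longrightarrow0 .$$
The module $\Tor_1^{A'}(M',A'/\ker x_f)$ lies in $\cC$, since it is computed by a complex of finite direct sums of copies of $M'$. Hence $\Tor_1^{A'}(M',E')$ is dual to an admissible unitary $E'$-Banach representation on which $Z$ acts through $x_f$. By Theorem \ref{blocks}(3) it is a direct sum of copies of $\Pi_f^*$, so its $h_0$ vanishes by Lemma \ref{local}(1). This proves the claim.

The map \eqref{fibre} respects the involutions. Let $v_f\in\Pi_f$ be the image of $\mathbf 1_K\otimes P_0$, so that $\phi(v_f)=\phi(P_0)$ for $\phi\in H_f$.

\textbf{Claim 2.} The space $h_1^{\varepsilon_k}(\Pi_f^*)$ is a line, on which $\langle\cdot,v_f\rangle$ is injective.

By Theorem \ref{FH}, \eqref{period} and Lemma \ref{vectors}(1), there are a split $\eta'$ and a $\phi\in H_f$ with $\langle\phi^*[\eta'],v_f\rangle\neq0$. By \eqref{sign}, the form $\langle\cdot,v_f\rangle$ is non-zero on $h_1^{\varepsilon_k}(\Pi_f^*)$. In particular, Claim 1 shows that $h_1^{\varepsilon_k}(M')[1/t]$ has positive rank.

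This reasoning applies to every form whose point lies in $U$. Since $U$ is thick, there are such forms in all large even weights, and so with both values of $\varepsilon_k$. Thus both $h_1^+(M')[1/t]$ and $h_1^-(M')[1/t]$ have positive rank. Using Claim 1 at $f$ again, both eigenspaces in $h_1(\Pi_f^*)$ are non-zero. Their dimensions add up to $2$ by Lemma \ref{local}(1), which proves the claim.

By the two claims, $[\eta]_U^{\varepsilon_k}$ vanishes at $x_f$ if and only if $\langle\phi^*[\eta]^{\varepsilon_k},v_f\rangle=0$ for all $\phi\in H_f$. By \eqref{sign} and Lemma \ref{vectors}(1), this number is $\mathrm{Per}_\eta(\phi)$. We conclude by \eqref{period}.
\end{proof}

We say that $(U,\varepsilon)$ is a \emph{vanishing stratum} for $\eta$ if $U$ is thick and $[\eta]_U^\varepsilon=0$. Put
$$\cF(\eta)=\{f\in\cF:\ L(\half,f\otimes\eta)=0\}.$$

\begin{cor}\label{dichotomy}
Let $\eta$ be split, and suppose that $\cF(\eta)$ is not thin. Then there is a vanishing stratum $(U,\varepsilon)$ for $\eta$. Moreover $\cF(\eta)$ contains every $f\in\cF_k^\circ$ with $\varepsilon_k=\varepsilon$ and $x_f\in U$.
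\end{cor}
\begin{proof}
The forms that are ordinary at $p$, and those whose point lies in a stratum that is not thick, make up a thin set. So for some thick $U$ and some $\varepsilon$, the set of $f\in\cF(\eta)$ with $x_f\in U$ and $\varepsilon_k=\varepsilon$ is not thin. By Proposition \ref{closed}, their points lie in the zero locus of $[\eta]^\varepsilon_U$. This locus is closed, so it is all of $U$ by Proposition \ref{strata}(2). As $A/\fp$ is a domain, $[\eta]^\varepsilon_U=0$. The last assertion follows from Proposition \ref{closed}.
\end{proof}

\section{Elimination of Vanishing Strata}
The sets $\cF(\eta)$ are defined without reference to a prime. This allows us to apply \S4 at different primes and to compare the results.

\begin{prop}\label{transfer}
If $\cF(1)$ is not thin, then $\cF(\chi_q)$ is not thin for any prime $q\equiv1\bmod 8N$.
\end{prop}
\begin{proof}
We apply \S4 with $p=q$. By Corollary \ref{dichotomy} there is a vanishing stratum $(U,\varepsilon)$ for $\eta=1$, say $U=V(\fp)\setminus V(t)$. Then $t^n[1]^\varepsilon$ maps to zero in $h_1(M/\fp M)$ for some $n$.

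Let $f\in\cF_k^\circ$ be such that $\varepsilon_k=\varepsilon$ and the twisted point $x'_f$ lies in $U$. For $\phi\in H_f$, the vector $v'_\phi$ of Lemma \ref{vectors}(2) is an eigenvector for $A$ with character $x_f'$. It is killed by $\fp$, so pairing with it factors through $h_1(M/\fp M)$. By \eqref{sign},
$$0=\langle t^n[1]^\varepsilon,v'_\phi\rangle=x'_f(t)^n\,\delta_1(v'_\phi)=x'_f(t)^n\,\mathrm{Per}_{\chi_q}(\phi).$$
Since $x_f'(t)\neq0$, \eqref{period} gives $f\in\cF(\chi_q)$. By the second formula of Lemma \ref{count}, each weight $k$ with $\varepsilon_k=\varepsilon$ has at least $r(U)k/(2N)-O(1)$ such forms $f$.
\end{proof}

\begin{prop}\label{analytic}
Let $\cQ$ be a set of primes $q\equiv1\bmod 8N$ of positive upper density among all primes, and let $\cS=\bigcap_{q\in\cQ}\cF(\chi_q)$. Then
$$\liminf_{R\to\infty}\ \frac1{R^2}\sum_{R<k\leq2R}|\cS\cap\cF_k|=0 .$$
\end{prop}
\begin{proof}
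There are $\kappa>0$ and a sequence of $X\to\infty$ such that $\cP=\cQ\cap(\sqrt X,X]$ has at least $\kappa\,\pi(X)$ elements. All limits below are taken along this sequence, with $R=X^{100}$. After passing to a subsequence, we may assume that for each $n$ the number $b(n)$ of \eqref{defB} tends to a limit $c(n)$.

By Lemma \ref{characters}(1), $\sum_\ell c(\ell)^2<\infty$. Since $\psi\neq1$, we can therefore choose a prime $\ell_0\nmid N$ with $\psi(\ell_0)\neq1$ and $|c(\ell_0)|<\half$. Put
$$\cP^\pm=\{q\in\cP:\ \chi_q(\ell_0)=\pm1\}.$$
For large $X$, each of these sets has at least $\kappa\,\pi(X)/5$ elements. Define $b^\pm$ and $B^\pm$ by \eqref{defB} for $\cP^\pm$, and pass to a further subsequence so that $b^\pm(n)\to c^\pm(n)$ for each $n$. The $c^\pm$ satisfy the hypotheses of Lemma \ref{model}: the identities are clear, and the convergence follows from Lemma \ref{characters}(2).

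We claim that $(B^+,B^-)$, under $\EE_R$, converges in distribution to $(\mathbf B^+,\mathbf B^-)$. By \eqref{orth} the total mass tends to $1$, and any finite set of the $e_f(\ell)$ converges in distribution to the corresponding $x_\ell$. This gives the claim for the sums truncated at a fixed $n_0$. By \eqref{orth} and Lemma \ref{characters}(2), the tails have mean square $O(n_0^{-1/2})+o(1)$. The claim follows.

For any $u$ of modulus one,
$$|\mathrm{Im}(B^+\overline{B^-})|\leq|\mathrm{Re}(uB^+)|\,|B^-|+|B^+|\,|\mathrm{Re}(uB^-)| .$$
Take for $u$ the number $u_f$ of Lemma \ref{phase}, which is the same for $\cP^+$ and $\cP^-$. The $B^\pm$ have bounded mean square, so that lemma gives
$$\EE_R\big[\mathbf 1_\cS\cdot|\mathrm{Im}(B^+\overline{B^-})|\big]\longrightarrow0 .$$
With the claim, this shows that for every $y>0$,
$$\limsup\EE_R[\mathbf 1_\cS]\leq\mathrm{Prob}\big(|\mathrm{Im}(\mathbf B^+\overline{\mathbf B^-})|\leq y\big).$$
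By Lemma \ref{model} the right side tends to $0$ with $y$. Hence $\EE_R[\mathbf 1_\cS]\to0$, and Lemma \ref{natural} finishes the proof.
\end{proof}

\section{Main Results}
We now prove Theorem \ref{intro}. There are only finitely many characters modulo $N$, so it is enough to treat one at a time.

\begin{thm}\label{main}
Let $\psi$ be a non-trivial even Dirichlet character modulo $N$. The number of $f\in\cF_k$ with $L(\half,f)=0$ is bounded independently of the even weight $k$.
\end{thm}
\begin{proof}
Suppose that $\cF(1)$ is not thin. Fix a prime $p\equiv1\bmod 8N$, together with its strata. Let $q\equiv1\bmod 8Np$ be a prime. By quadratic reciprocity $\chi_q(p)=1$, so $\chi_q$ is split for $p$. By Proposition \ref{transfer}, $\cF(\chi_q)$ is not thin. Corollary \ref{dichotomy}, applied at $p$, gives a vanishing stratum $(U,\varepsilon)$ for $\chi_q$.

There are only finitely many pairs $(U,\varepsilon)$. So one pair occurs for all $q$ in a set $\cQ$ of positive upper density among the primes. Then $\cS=\bigcap_{q\in\cQ}\cF(\chi_q)$ contains every $f\in\cF_k^\circ$ with $\varepsilon_k=\varepsilon$ and $x_f\in U$. By Lemma \ref{count},
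$$|\cS\cap\cF_k|\geq\frac{r(U)}{2N}\,k-O(1)$$
for all $k$ in one even class modulo $4$. Since $r(U)>0$, this contradicts Proposition \ref{analytic}.
\end{proof}

\begin{cor}\label{twists}
Let $N_0\geq1$, let $F/\Q$ be a finite abelian extension, and let $F_2$ be the compositum of its subfields of degree at most two. There is a constant $C(N_0,F)$ such that, in each even weight $k$, all but at most $C(N_0,F)$ newforms $f$ on $\Gamma_0(N_0)$ have the following properties.
\begin{enumerate}
\item $L(\half,f\otimes\chi)\neq0$ for every character $\chi$ of $\mathrm{Gal}(F/\Q)$ of order greater than two.
\item For every finite place $\lambda$ of the coefficient field of $f$, the Bloch--Kato Selmer groups of the self-dual Galois representation $V=V_{f,\lambda}(k/2)$ satisfy
$$H^1_{\mathrm f}(F,V)=H^1_{\mathrm f}(F_2,V).$$
\end{enumerate}
\end{cor}
\begin{proof}
Let $\chi$ have conductor $m$ and order greater than two. The newform $f\otimes\chi$ has level dividing $N_0m^2$ and the non-trivial even nebentypus $\chi^2$, and it determines $f$. Applying Theorem \ref{main} to the finitely many $\chi$ gives (1).

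By \cite[Theorem 14.2]{Kat04}, if $L(\half,f\otimes\chi)\neq0$ then the $\chi$-part of $H^1_{\mathrm f}(F,V)$ is zero. For $f$ as in (1), only characters of order at most two can therefore occur in this group. So $\mathrm{Gal}(F/F_2)$ acts trivially on it, which gives (2).
\end{proof}

\end{document}
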